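# Affinoid curves inside the eigencurve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge 5$. We show that, after a finite extension of its base field, every smooth $p$-adic affinoid curve is an open subspace of an irreducible component of an eigencurve of squarefree tame level, in any prescribed positive slope. The weight and the $U_p$-eigenvalue along the curve can be made to approximate those of a given family of local trianguline representations. We also show that the relevant part of the full eigencurve has trivial dualizing sheaf, so that it is necessary there to pass to a component.

**Contents.** 1. Introduction. 2. Deformation spaces. 3. Prescribing the equations of a deformation ring. 4. Application to the eigencurve. 5. Appendix.

## 1. Introduction

Fix a prime $p\ge5$. In this article we use level raising to determine which smooth affinoid curves occur in $p$-adic families of modular forms of positive slope.

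For $N$ prime to $p$, let $\mathcal E(N)$ be the reduced cuspidal eigencurve of tame level $\Gamma_0(N)$, formed with $U_p$ and the Hecke operators away from $Np$ ([CM], [Bu]). It has a weight map to the space $\mathcal W$ of characters of $\mathbb Z_p^\times$. Coleman and Mazur raised the problem of understanding its geometry, in particular the genus of its components and the behaviour of the weight map. Precise descriptions are available near the boundary of $\mathcal W$ ([BK], [LWX]). In the other direction, Ramakrishna [R2] raised the level to produce components of Hida families of degree at least $4$ over weight space. We consider the general inverse problem: *which curves occur as $N$ varies?* The answer is as follows (Corollary 4.4).

**Theorem 1.1.** *Let $C$ be a smooth, geometrically connected affinoid curve over a finite extension $E$ of $\mathbb Q_p$, and let $h>0$ be rational. There are a finite extension $E'/E$, a squarefree integer $N$, and an open immersion of $C_{E'}$ into an irreducible component of $\mathcal E(N)$, along which the slope is constant and equal to $h$.*

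Here $C_{E'}$ is viewed as a space over $\mathbb Q_p$. A smooth, connected, separated, quasi-compact rigid curve is affinoid or proper [FM], and the eigencurve contains no proper curve. So properness is the only geometric obstruction. For example, every smooth affine curve over $\overline{\mathbb F}_p$ is the reduction of a family of slope $h$.

The embedding can be made to follow prescribed local data. Fix a representation $\bar\rho:G_{\mathbb Q}\to \mathrm{GL}_2(\mathbb F_p)$ such that:

> **(H)** $\bar\rho$ is surjective with cyclotomic determinant, its restriction $\bar r$ to $G_{\mathbb Q_p}$ is absolutely irreducible, and inertia acts unipotently at every prime $\ell\ne p$.

Let $\varepsilon$ be the cyclotomic character and $\mathcal T$ the space of characters of $\mathbb Q_p^\times$. For $\delta\in\mathcal T$ put $\delta_0=\delta|_{\mathbb Z_p^\times}$. Let $\mathcal E(N,\bar\rho)$ be the space of pairs $(\rho,\delta)$ such that $\rho$ is a deformation of $\bar\rho$ of determinant $\varepsilon$, and $\rho\otimes(\delta_0\circ\varepsilon)$ is attached to a point of $\mathcal E(N)$ with $U_p$-eigenvalue $\delta(p)$. Over each connected component of $\mathcal T$, this is a union of connected components of $\mathcal E(N)$, with weight map $\delta_0^2$.

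Let $\mathcal U\subset\mathcal T$ be the open set of those $\delta$ for which $(\varepsilon\delta,\delta^{-1})$ is a regular parameter of a trianguline lift of $\bar r$ (§2.2). We prove the following approximation theorem (Theorem 4.2).

**Theorem 1.2.** *Let $C$ be a smooth connected affinoid curve over $\mathbb Q_p$ whose canonical bundle is a square, and let $c:C\to\mathcal U$ be a morphism. There are open immersions $j$ of $C$ into irreducible components of spaces $\mathcal E(N,\bar\rho)$, with $N$ squarefree, such that $\delta\circ j$ is arbitrarily close to $c$. If $\delta_0\circ c:C\to\mathcal W$ is étale, one can also require $\delta_0\circ j=\delta_0\circ c$.*

In particular, every finite étale cover of the closed disc is the weight map of a Coleman family (Corollary 4.5). The full eigencurve is more constrained than its components (Theorem 4.1).

**Theorem 1.3.** *For $N$ squarefree, the part of $\mathcal E(N,\bar\rho)$ above $\mathcal U$ is a local complete intersection with trivial dualizing sheaf.*

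Thus, if $\Omega^1_C$ is non-trivial, the image of $C$ in Theorem 1.2 must meet other components. None of our results on the existence of embeddings bounds the level.

Above $\mathcal U$, the eigencurve is cut out in a space of local Galois representations by the relations of a global deformation ring. We show that raising the level allows these relations to be prescribed to any finite precision (Theorem 3.3). This uses Ramakrishna's auxiliary primes [R1] and the two-prime argument of Khare, Larsen and Ramakrishna [KLR]. That paper and [KR] construct lifts with prescribed local behaviour over discrete valuation rings.

A curve cut out in this way has trivial normal bundle. We remove the resulting condition on $\Omega^1_C$ by placing a theta characteristic of $C$ in the local representation at one prime where $\bar\rho$ is trivial. The non-triviality of the canonical class of the Steinberg deformation ring at such a prime also underlies Manning's work on multiplicities [Ma]. To return to modular forms we use Emerton's theorem [Em] and the smoothness theorem of Breuil, Hellmann and Schraen [BHS].

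Section 2 describes the deformation spaces. Section 3 proves the approximation theorem for deformation rings, and Section 4 deduces Theorems 1.1–1.3. Two technical lemmas are in the appendix.

*Notation.* We write $G_v=G_{\mathbb Q_v}$, and $G_T$ for the Galois group of the maximal extension of $\mathbb Q$ unramified outside $T\cup\{\infty\}$. Local class field theory sends $p$ to a geometric Frobenius, so $\varepsilon$ corresponds to $z\mapsto z|z|$. Its Hodge–Tate weight is $1$. The unramified character of $\mathbb Q_p^\times$ sending $p$ to $\alpha$ is $\mathrm{unr}(\alpha)$.

Coefficient rings are complete noetherian local with residue field $\mathbb F_p$, and we put $\mathfrak t_A=\mathrm{Hom}(\mathfrak m_A/(\mathfrak m_A^2,p),\mathbb F_p)$. All lifts have determinant $\varepsilon$. We put $M=\mathrm{ad}^0\bar\rho$, $M^*=M(1)$ and $h^0_v=\dim H^0(G_v,M)$. The modules $M$ and $M^*$ are absolutely irreducible and not isomorphic. Local Tate pairings are written $\langle\ ,\ \rangle_v$. The conductor of $\bar\rho$ is $N_0$.

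Two maps from an affinoid to a component of $\mathcal T$ are *close* if their values on $p$ and on $1+p$ are uniformly close.

## 2. Deformation spaces

### 2.1. Local conditions away from $p$

A *local condition* at $v$ is a quotient $R_v$ of the universal lifting ring of $\bar\rho|_{G_v}$ whose points are stable under strict equivalence. It has a tangent space $L_v\subset H^1(G_v,M)$, and
$$\dim\mathfrak t_{R_v}=\dim L_v+3-h_v^0 .$$
If two lifts to $A$ satisfy the condition and agree modulo an ideal $I$ with $\mathfrak m_AI=0$, they differ by a class in $L_v\otimes I$ ([CHT, §2.2]).

Let $\ell\neq p$. By (H), a lift of $\bar\rho|_{G_\ell}$ is tame. It is determined by the image $\Phi$ of an arithmetic Frobenius and the image $1+n$ of a generator of tame inertia. We use three conditions.

**The unipotent condition** is $\mathrm{tr}\,n=0$. Its rigid generic fibre is open in the analytification of
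$$\{(\Phi,n)\in\mathrm{GL}_2\times\mathfrak{sl}_2:\ \det\Phi=\ell,\ \Phi n\Phi^{-1}=\ell n\}.$$
Both the locus $n=0$ and its complement have dimension $3$. The scheme is cut out by three equations in a smooth variety of dimension $6$ with trivial canonical bundle. Hence it is a complete intersection with trivial dualizing sheaf. For $\ell\mid N_0$ this is the minimal condition, and $R_\ell$ is a power series ring in three variables over $\mathbb Z_p$ ([CHT, §2.4.4]).

**The special condition** is defined when $\bar\rho|_{G_\ell}$ is trivial, by the equations
$$\mathrm{tr}\,n=0,\qquad \mathrm{tr}\,\Phi=\ell+1,\qquad(\Phi-\ell)n=n(\Phi-1)=0 .$$
After inverting $p$, the matrix $e=(\Phi-1)/(\ell-1)$ is an idempotent of rank one. So the generic fibre $Y_\ell$ is the open subspace, where $(\ell-1)e$ and $n$ have topologically nilpotent entries, of the smooth threefold
$$\{(e,n):\ e^2=e,\ \mathrm{tr}\,e=1,\ n=en(1-e)\}.$$
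Let $\mathcal L=\mathrm{im}\,e$, so that $\ker e\simeq\mathcal L^{-1}$. The variety of idempotents has tangent bundle $\mathcal L^2\oplus\mathcal L^{-2}$, and $n$ varies in $\mathcal L^2$. Therefore
$$\omega_{Y_\ell}\simeq\mathcal L^{-2}.\tag{2.1}$$

**The Steinberg condition** is defined at *auxiliary* primes. These are the primes $q\nmid pN_0$ such that $q\not\equiv\pm1\pmod p$ and $\bar\rho(\mathrm{Frob}_q)$ has eigenvalues $q$ and $1$. We recall their standard description.

**Lemma 2.1.** *At an auxiliary prime, the lifts to $A$ are, in suitable bases, exactly those that send Frobenius and the inertia generator to*
$$\begin{pmatrix}q(1+t)^{-1}&0\\0&1+t\end{pmatrix},\qquad\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad t,u\in\mathfrak m_A,\quad tu=0 .$$

*Proof.* Diagonalize $\Phi$ and argue by induction on the length of $A$. In a small extension, the tame relation shows that the errors in the diagonal entries of $n$ are killed by $q-1$, and that the error in its lower left entry is killed by $q^2-1$. These errors therefore vanish. The tame relation then reads $tu=0$. ∎

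We write $t_q(\rho)$ for $t$. The Steinberg condition is $t_q=0$. Its ring is a power series ring in three variables.

The space $H^1(G_q,M)$ has dimension $2$. It is the direct sum of the unramified line and the line $L_q=\ker dt_q$. The unramified line of $H^1(G_q,M^*)$ is the annihilator of the unramified line of $H^1(G_q,M)$.

### 2.2. The trianguline surface

Let $R_{\bar r}$ be the universal deformation ring of $\bar r$, and $\mathfrak X_p$ its generic fibre. At $p$ we always use the full lifting ring $R_p$, which is a power series ring in three variables over $R_{\bar r}$.

A pair of characters $(\delta_1,\delta_2)$ is *regular* if neither $\delta_1/\delta_2$ nor its inverse is of the form $z^{-i}$ or $\varepsilon z^i$ with $i\geq0$. Let $\mathcal R$ be the Robba ring. Let $\mathcal U\subset\mathfrak X_p\times\mathcal T$ be the set of pairs $(r,\delta)$ such that $(\varepsilon\delta,\delta^{-1})$ is regular and there is an exact sequence
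$$0\to\mathcal R(\varepsilon\delta)\to D_{\rm rig}(r)\to\mathcal R(\delta^{-1})\to0.\tag{2.2}$$

**Proposition 2.2.** *The set $\mathcal U$ is a smooth surface, Zariski open in a closed subspace $X$ of $\mathfrak X_p\times\mathcal T$. The projection $\mathcal U\to\mathcal T$ is an open immersion, and $\mathcal U\to\mathfrak X_p$ is unramified.*

*Proof.* By [BHS, Théorème 2.6], the framed trianguline lifts of $\bar r$ with a regular parameter and arbitrary determinant form a Zariski open subset of their closure. This subset has dimension $7$ and is smooth over $\mathcal T^2$. Removing the three framing variables gives a space étale over $\mathcal T^2$. We restrict it to parameters of the form $(\varepsilon\delta,\delta^{-1})$.

The extension (2.2) is non-split because $r$ is irreducible, and the group of such extensions has dimension one [Co]. So $\delta$ determines $r$. The étale map $\mathcal U\to\mathcal T$ is thus injective on geometric points, and is an open immersion.

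Finally, a triangulation with regular parameter extends in at most one way to a given deformation of $r$ ([BC, Proposition 2.3.6]). This is the last assertion. ∎

### 2.3. Global deformation rings

Let $S$ be a finite set of primes containing those that divide $pN_0$, with a local condition $R_v$ at each $v\in S$. Put $R_{\rm loc}=\widehat\bigotimes_{v\in S}R_v$. For a finite set $Q$ of auxiliary primes outside $S$, let $R_Q$ represent the deformations of $\bar\rho$ that are unramified outside $S\cup Q$, satisfy the given conditions at $S$, and are Steinberg at $Q$. A choice of framings of the universal deformation at the primes of $S$ makes $R_Q$ an $R_{\rm loc}$-algebra.

**Lemma 2.3.** *The kernel of any surjection of $R_{\rm loc}$-algebras $R_{\rm loc}[[x_1,\dots,x_m]]\to R_Q$ is generated by $m+3|S|+1$ elements.*

*Proof.* The minimal number of relations, minus the number of variables, does not depend on the surjection. So it suffices to find one presentation.

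Put $s=|S\cup Q|$. By [K2, Proposition 4.1.5], the ring framed at $S\cup Q$ has, for some $a$, a presentation over the tensor product of the local rings with $a+s-1$ variables and $a+1$ relations. Fixing the framings adds $4s-1$ relations. The relations then outnumber the variables by $3s+1$. Each prime of $Q$ contributes three more variables over $R_{\rm loc}$, which gives the result. ∎

## 3. Prescribing the equations of a deformation ring

### 3.1. Choosing auxiliary primes

Let $A$ be a finite coefficient ring. Call a lift $\rho:G_{\mathbb Q}\to\mathrm{GL}_2(A)$ *full* if the induced map $\mathfrak t_A\to H^1(G_{\mathbb Q},M)$ is injective. We then regard $\mathfrak t_A$ as a subspace of $H^1(G_{\mathbb Q},M)$.

For $a\in\mathfrak m_A$, let $\mathcal P(\rho,a)$ be the set of primes $q\notin S$ at which $\rho$ is unramified and $\rho(\mathrm{Frob}_q)$ is conjugate to
$$\gamma=\mathrm{diag}\bigl(2(1+a)^{-1},\,1+a\bigr).$$
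These primes are auxiliary and satisfy $t_q(\rho)=a$. If $a\in pA$, every class in $\mathfrak t_A$ restricts to zero at them.

**Lemma 3.1.** *Let $\rho$ be full. Let $h_1,\dots,h_b\in H^1(G_{\mathbb Q},M)$ be linearly independent modulo $\mathfrak t_A$, and let $\varphi_1,\dots,\varphi_d\in H^1(G_{\mathbb Q},M^*)$ be linearly independent. Then $\mathcal P(\rho,a)$ has positive density. As $q$ runs through it, the pair*
$$\bigl((dt_q(h_i))_i,\ (\varphi_j|_{G_q})_j\bigr)$$
*is equidistributed in $\mathbb F_p^b\times\mathbb F_p^d$, the second vector being defined up to a common non-zero scalar.*

*Proof.* By Lemma 5.1, the element $\gamma$ lies in the image of $\rho$, and the classes define a surjection $\ker\rho\to M^b\oplus (M^*)^d$. For almost all $q$, their restrictions to $G_q$ are their values at Frobenius in the lines $M/(\gamma-1)M$ and $M^*/(\gamma-1)M^*$. Now apply Chebotarev's theorem. ∎

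### 3.2. Lifting with given local restrictions

The next proof adapts the argument of [KLR] to arbitrary finite coefficient rings.

**Proposition 3.2.** *Let $A'\to A$ be a surjection of finite coefficient rings with kernel of order $p$. Let $\rho$ be a full lift to $A$, unramified outside $S\cup Q$ and Steinberg at $Q$. For $v\in S$, let $r'_v$ be a lift of $\rho|_{G_v}$ to $A'$.*

*Then there are a finite set $Q'\supset Q$ of auxiliary primes and a full lift $\rho'$ of $\rho$ to $A'$ which is unramified outside $S\cup Q'$, Steinberg at $Q'$, and strictly equivalent to $r'_v$ at each $v\in S$.*

*Proof.* Identify the kernel with $\mathbb F_p$ and write $T=S\cup Q$. Let $\mathrm{Sha}^i_T$ denote the group of classes of $G_T$ that vanish at every prime of $T$.

Using Lemma 3.1, enlarge $Q$ by primes of $\mathcal P(\rho,0)$ until
$$\mathrm{Sha}^1_T(M^*)=0,\qquad\mathrm{Sha}^1_T(M)\subset\mathfrak t_A .$$
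The global Euler characteristic formula gives $H^1(G_T,M^*)\ne0$. Add to $Q$ one more prime $w\in\mathcal P(\rho,0)$ at which some class of this group is non-zero.

By duality $\mathrm{Sha}^2_T(M)=0$. Since $\rho$ lifts locally everywhere, it has a lift $\rho'':G_T\to\mathrm{GL}_2(A')$. Choose Steinberg lifts $r'_q$ for $q\in Q$. For $v\in T$, let $z_v\in H^1(G_v,M)$ be the class that changes $\rho''|_{G_v}$ into $r_v'$. Put
$$\lambda(\varphi)=\sum_{v\in T}\langle z_v,\varphi\rangle_v,\qquad\varphi\in H^1(G_T,M^*).$$
We are free to alter $z_w$ by an element of $L_w$, so we may assume $\lambda\ne0$. Fix $\varphi_0$ with $\lambda(\varphi_0)=2$.

Let $\mathcal Q$ be the set of primes $q\in\mathcal P(\rho,0)\setminus T$ for which restriction to $G_q$ has kernel $\ker\lambda$ on $H^1(G_T,M^*)$. It has positive density by Lemma 3.1. For $q\in\mathcal Q$, consider the exact Poitou–Tate sequence
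$$H^1(G_{T\cup\{q\}},M)\to\bigoplus_{v\in T}H^1(G_v,M)\oplus\frac{H^1(G_q,M)}{H^1_{\rm unr}(G_q,M)}\to H^1(G_T,M^*)^\vee .$$
It provides a class $h_q$ whose restriction at each $v\in T$ is $z_v/2$. Reciprocity gives $\langle h_q,\varphi_0\rangle_q=-1$, so $h_q$ is ramified at $q$.

There is also a class $\varphi_q\in H^1(G_{T\cup\{q\}},M^*)$ ramified at $q$. Indeed, by Poitou–Tate duality this amounts to the vanishing of $\mathrm{Sha}^1_T(M)$ at $q$, which holds because $\mathrm{Sha}^1_T(M)\subset\mathfrak t_A$.

Choose $\beta\in\mathbb F_p$ such that
$$\mathcal Q_\beta=\{q\in\mathcal Q:\ t_q(\rho'')+dt_q(h_q)=\beta\}$$
has positive upper density. We claim that $\mathcal Q_\beta$ contains distinct primes $q,q'$ with
$$dt_q(h_{q'})=dt_{q'}(h_q)=-\beta.\tag{3.1}$$

Take distinct $q_1,\dots,q_k\in\mathcal Q_\beta$. For any other $q\in\mathcal Q$, reciprocity for $h_q$ and $\varphi_{q_i}$ gives
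$$\langle h_q,\varphi_{q_i}\rangle_{q_i}=\frac{\varphi_{q_i}|_{G_q}}{\varphi_0|_{G_q}}-\frac12\sum_{v\in T}\langle z_v,\varphi_{q_i}\rangle_v .$$
The left side is $dt_{q_i}(h_q)$ times a non-zero constant independent of $q$.

Because of their ramification, the $h_{q_i}$ are independent modulo $\mathfrak t_A$, and the $\varphi_{q_i}$ are independent modulo $H^1(G_T,M^*)$. By Lemma 3.1, the vector
$$\bigl(dt_q(h_{q_i}),\,dt_{q_i}(h_q)\bigr)_{1\le i\le k}$$
is therefore equidistributed in $\mathbb F_p^{2k}$ as $q$ runs through $\mathcal Q$. The primes $q$ for which (3.1) fails with $q'=q_i$ for every $i$ have relative density $(1-p^{-2})^k$ in $\mathcal Q$. For large $k$ they cannot exhaust $\mathcal Q_\beta$. This proves the claim.

Put $\rho'=(1+h_q+h_{q'})\rho''$. It has the required restrictions at $T$, and it is Steinberg at $q$ and $q'$ by (3.1). A vector of $\mathfrak t_{A'}$ outside $\mathfrak t_A$ gives a class ramified at $q$, hence a non-zero class. So $\rho'$ is full. ∎

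### 3.3. The approximation theorem

**Theorem 3.3.** *Let $P=R_{\rm loc}[[x_1,\dots,x_m]]$, with maximal ideal $\mathfrak m$, and put $r=m+3|S|+1$. Let $f_1,\dots,f_r\in pP$ and $D\ge2$. Then there is a finite set $Q$ of auxiliary primes such that, for a suitable choice of framings,*
$$R_Q\simeq P/(f_1',\dots,f'_r)\qquad\text{with}\qquad f_i'\equiv f_i\pmod{\mathfrak m^D},$$
*as $R_{\rm loc}$-algebras.*

*Proof.* Apply Proposition 3.2 along a composition series of $P/\mathfrak m^D$. We obtain a full lift $\rho$ to $P/\mathfrak m^D$. It is unramified outside $S\cup Q_0$ and Steinberg at a finite set $Q_0$ of auxiliary primes. At each $v\in S$ it is strictly equivalent to the tautological lift.

*Step 1: removing extra tangent vectors.* Let $H_{Q_0}$ be the tangent space of $R_{Q_0}$, and let $H^{\rm str}_{Q_0}$ be the subspace of classes that vanish at $S$. Let $H^*_{Q_0}\subset H^1(G_{S\cup Q_0},M^*)$ be the Selmer group dual to $H^{\rm str}_{Q_0}$; it has no condition at $S$. The Greenberg–Wiles formula reads
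$$\dim H^*_{Q_0}=\dim H^{\rm str}_{Q_0}+\sum_{v\in S}h_v^0+1.\tag{3.2}$$
In particular $H^*_{Q_0}\neq0$. The map $\mathfrak t_P\to\bigoplus_{v\in S}L_v$ is surjective, so $H_{Q_0}=H_{Q_0}^{\rm str}+\mathfrak t_P$.

Suppose that some $h\in H^{\rm str}_{Q_0}$ is not in $\mathfrak t_P$. Choose $q\in\mathcal P(\rho,0)\setminus Q_0$ at which both $h$ and some $\varphi\in H^*_{Q_0}$ are non-zero. Reciprocity with $\varphi$ shows that every class of $H^{\rm str}_{Q_0\cup\{q\}}$ is unramified at $q$. So this group is contained in $H^{\rm str}_{Q_0}$, and it does not contain $h$. Repeating this, we may assume that $H_{Q_0}=\mathfrak t_P$.

Then $\dim H^{\rm str}_{Q_0}=m+\sum_{v\in S}(3-h_v^0)$, and (3.2) gives $\dim H^*_{Q_0}=r$.

*Step 2: one prime for each equation.* Take a basis $\varphi_1,\dots,\varphi_r$ of $H^*_{Q_0}$. By Lemma 3.1, choose $q_i\in\mathcal P(\rho,f_i)\setminus Q_0$ such that $\varphi_j|_{G_{q_i}}\ne0$ exactly when $i=j$. Put $Q=Q_0\cup\{q_1,\dots,q_r\}$. We claim:

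> $(*)$ A class of $H^1(G_{S\cup Q},M)$ that lies in $L_v$ for all $v\in S\cup Q_0$ belongs to $\mathfrak t_P$, and is killed by every $dt_{q_i}$.

Indeed, subtract an element of $\mathfrak t_P$ so that the class vanishes at $S$. Reciprocity with $\varphi_i$ then shows that it is unramified at $q_i$. So it lies in $H_{Q_0}=\mathfrak t_P$. The second assertion holds because $f_i\in pP$.

By $(*)$, the tangent space of $R_Q$ is $\mathfrak t_P$. Put $J=(f_1,\dots,f_r)+\mathfrak m^D$. The lift $\rho\bmod J$ is Steinberg at $Q$. It therefore defines a map $R_Q\to P/J$, which is bijective on tangent spaces and hence surjective.

Choose a universal lift $\rho^{\rm univ}$ reducing to $\rho\bmod J$. Choose framings at $S$ in which it reduces to the tautological lifts modulo $J$. Lifting the $x_i$ to $R_Q$ gives a map of $R_{\rm loc}$-algebras $\pi:P\to R_Q$ whose composite with $R_Q\to P/J$ is the projection. Comparing tangent spaces shows that $\pi$ is surjective. Its kernel $K$ is contained in $J$.

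*Step 3: identifying the relations.* Let $B=P/(K+\mathfrak mJ+\mathfrak m^D)$. Both $\rho$ and $\rho^{\rm univ}$ give lifts to $B$, and these agree modulo the ideal $JB$, which is killed by $\mathfrak m$. They differ by a class in $H^1(G_{S\cup Q},M)\otimes JB$ that satisfies the local conditions at $S\cup Q_0$.

By $(*)$, the two lifts have the same parameters $t_{q_i}$. This parameter is $f_i$ for $\rho$ and $0$ for $\rho^{\rm univ}$. Thus $f_i=0$ in $B$. Nakayama's lemma gives $J=K+\mathfrak m^D$.

By Lemma 2.3, the ideal $K$ has $r$ generators. These generators, and the $f_i$, define two surjections $P^r\to J/\mathfrak m^D$. Since $P$ is local, the two surjections differ by an element of $\mathrm{GL}_r(P)$. Applying this matrix to the generators of $K$ gives the $f'_i$. ∎

## 4. Application to the eigencurve

### 4.1. Equations for the eigencurve

We use the following facts ([CM], [Bu], [K1]).

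The curve $\mathcal E(N,\bar\rho)$ is the Zariski closure of its classical points in the product of a global deformation space with $\mathcal T$. The fibres of its weight map are countable. Every irreducible component has a Zariski dense set of classical points that are crystalline at $p$, of weight large compared with their slope. Such points lie above $\mathcal U$, so $\mathcal E(N,\bar\rho)$ maps to $X$.

If $x\in\mathcal E(N)$ has $U_p$-eigenvalue $\alpha$, then $0$ is a Sen weight of $\rho_x$, and there is an injection
$$\mathcal R(\mathrm{unr}(\alpha))\hookrightarrow D_{\rm rig}(\rho_x^\vee)\tag{4.1}$$
by [K1, Theorem 6.3] and [Co].

We also use the following case of [Em, Theorem 1.2.4].

> *Under (H), let $\rho$ be a lift of $\bar\rho$ to a finite extension of $\mathbb Q_p$ that is unramified almost everywhere and trianguline at $p$. Then $\rho$ is a twist of the representation attached to an overconvergent cuspidal eigenform of finite slope.*

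Twisting by a Dirichlet character of conductor prime to $p$ preserves such forms. So we may take the twist to be unramified outside $p$, and the form then has trivial tame character.

Let $N$ be a squarefree multiple of $N_0$, prime to $p$. (For the other squarefree levels, $\mathcal E(N,\bar\rho)$ is empty.) Take $S$ to be the set of primes dividing $pN$, with the unipotent condition at each $\ell\mid N$. Let $\mathfrak X(N)$ be the generic fibre of $R_\emptyset$, and put
$$\mathcal Z(N)=\mathfrak X(N)\times_{\mathfrak X_p}\mathcal U .$$

**Theorem 4.1.** *The space $\mathcal Z(N)$ is the open subspace of $\mathcal E(N,\bar\rho)$ lying above $\mathcal U$. It is a local complete intersection with trivial dualizing sheaf.*

*Proof.* By density of classical points, that open subspace is a closed subspace of $\mathcal Z(N)$.

By Lemma 2.3, the space $\mathcal Z(N)$ is cut out by $r=m+3|S|+1$ equations in the product of $\mathcal U$, the unipotent spaces at the primes $\ell\mid N$, and an open polydisc of dimension $m+3$. By §2.1 and Proposition 2.2, this product is a local complete intersection of dimension $r+1$ with trivial dualizing sheaf. So every component of $\mathcal Z(N)$ has dimension at least one.

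Let $(\rho,\delta)\in\mathcal Z(N)$. By Emerton's theorem, $\rho\otimes(\eta\circ\varepsilon)=\rho_x$ for some $\eta\in\mathcal W$ and some point $x$ of an eigencurve $\mathcal E(N')$.

Suppose that $\delta_0$ is fixed. Then the difference of the Sen weights of $\rho_x$ is fixed up to sign. This leaves countably many possibilities for the weight of $x$, hence for $(N',x)$, and hence for $\rho$. The fibres of $\mathcal U\to\mathfrak X_p$ are discrete. So the fibres of $\mathcal Z(N)\to\mathcal W$ are countable, and have dimension zero. Every component of $\mathcal Z(N)$ is therefore a curve of non-constant weight. It follows that $\mathcal Z(N)$ is a local complete intersection with trivial dualizing sheaf.

Now suppose that the Sen weights of $\rho$ do not differ by an integer. Then (2.2) is the only triangulation of $\rho$. Indeed, any other saturated submodule of rank one would be isomorphic to $\mathcal R(z^i\delta^{-1})$ with $i\geq1$, and the Sen weights would differ by $i$. Likewise, the image of (4.1) is saturated, because $0$ is the only integral Sen weight of $\rho_x$. Dualizing (4.1) and comparing with (2.2) gives $\eta=\delta_0$ and $\alpha=\delta(p)$. Thus $(\rho,\delta)\in\mathcal E(N',\bar\rho)$.

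Let $Z$ be an irreducible component of $\mathcal Z(N)$. It has uncountably many points of the kind just considered. So there is one $N'$ such that uncountably many of its points lie on $\mathcal E(N',\bar\rho)$. Hence $Z$ lies in an irreducible component $Z'$ of that curve.

The conditions defining $\mathfrak X(N)$ are closed, so they hold on $Z'$. By local-global compatibility, the classical points of $Z'$ have tame level dividing $N$. Therefore $Z'\subset\mathcal E(N,\bar\rho)$, and $Z$ is the part of $Z'$ above $\mathcal U$.

It remains to show that $\mathcal Z(N)$ is reduced. We argue as in [BHS, §4.2]. The space is Cohen–Macaulay, so it suffices to find a smooth point on each component. Take a classical crystalline point $(\rho,\delta)$ of large weight.

A tangent vector at this point along which $\delta_0$ is constant is determined by its class in $H^1(G_S,\mathrm{ad}^0\rho)$, by Proposition 2.2. That class is de Rham at $p$ by [BC, Proposition 2.3.4]. The local components of a cusp form are generic, so the class lies in $H^1_f(\mathbb Q,\mathrm{ad}^0\rho)$. The form has no complex multiplication, by (H). Hence this group vanishes by [NT, Theorem B]. The tangent space thus has dimension one. ∎

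### 4.2. Embedding an affinoid curve

**Theorem 4.2.** *Let $C=\mathrm{Sp}\,A$ be a smooth connected affinoid curve over $\mathbb Q_p$ such that $\Omega^1_C$ is a square, and let $c:C\to\mathcal U$ be a morphism. There are open immersions $j$ of $C$ into irreducible components of spaces $\mathcal Z(N)$ with $\delta\circ j$ arbitrarily close to $c$. If $\delta_0\circ c$ is étale, they can be chosen with $\delta_0\circ j=\delta_0\circ c$.*

*Proof.* *Step 1: a local embedding with free conormal bundle.* Choose a line bundle $L$ with $L^{-2}\simeq\Omega^1_C$. Since $A$ is a Dedekind domain, $L\oplus L^{-1}$ is free. So $L$ is the image of an idempotent $e\in M_2(A)$.

Choose a prime $\ell_0$ that splits completely in $\mathbb Q(\bar\rho,\mu_{p^a})$, where $a$ is so large that $p^ae$ has topologically nilpotent entries. Then $(e,0)$ defines a map $C\to Y_{\ell_0}$.

Let $S$ consist of the primes dividing $pN_0\ell_0$. Impose the unipotent condition at the primes dividing $N_0$, and the special condition at $\ell_0$. Choose affinoid generators $a_1,\dots,a_m$ of $A$ over $\mathbb Q_p$. Put $P=R_{\rm loc}[[x_1,\dots,x_m]]$ and $r=m+3|S|+1$.

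The generic fibre of $P$ is $\mathfrak X_p\times Y_{\ell_0}\times\mathbb B$, where $\mathbb B$ is an open polydisc whose coordinates include the $x_i$. The space
$$Y=\mathcal U\times Y_{\ell_0}\times\mathbb B$$
is smooth of dimension $r+1$, and is unramified over that generic fibre.

Define $\iota:C\to Y$ using $c$, the map $(e,0)$, and $x_i=pa_i$, with the other coordinates of $\mathbb B$ equal to zero. Then $\iota$ is unramified. The module
$$\mathcal N=\ker(\iota^*\Omega^1_Y\to\Omega^1_C)$$
is projective of rank $r$. By (2.1), its determinant is $L^{-2}\otimes(\Omega_C^1)^{-1}$, which is trivial. Hence $\mathcal N$ is free.

*Step 2: equations for $C$.* Write $P$ as a quotient of a power series ring over $\mathbb Z_p$ whose variables include the $x_i$. Let $\mathbb D$ be a closed polydisc in these variables that contains the image of $C$. Take all its radii less than $1$, and take the radius $|p|$ for the $x_i$. Then $C\to\mathbb D$ is a closed immersion.

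The map $\Omega^1_{\mathbb D}|_C\to\iota^*\Omega^1_Y$ is surjective. So there are functions $g_1,\dots,g_r\in\mathcal O(\mathbb D)$ that vanish on $C$ and whose differentials form a basis of $\mathcal N$.

We can move $\iota$ in every direction of $Y$. To do so, translate the coordinates $\delta(p)$ and $\delta(1+p)$ and those of $\mathbb B$. Also replace $(e,0)$ by the conjugate of $(e,\,eZ'(1-e))$ under $1+Z$, where $Z,Z'$ are small matrices. Since $C$ is quasi-compact and $\mathcal U$ is open in $\mathcal T$, this defines a map
$$\Psi:C\times\mathbb D'\to Y$$
for a sufficiently small closed polydisc $\mathbb D'$. It takes values above $\mathbb D$ and satisfies $\Psi(\cdot,0)=\iota$. Its derivative in the $\mathbb D'$-directions surjects onto $\iota^*T_Y$.

Hence $g\circ\Psi$ vanishes at the origin of $\mathbb D'$ and has surjective Jacobian there. If $\delta_0\circ c$ is étale, we omit the translation of $\delta(1+p)$. The remaining directions span a complement to $T_C$, so the Jacobian is still surjective.

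Now apply Lemma 5.2. For every $g'\in\mathcal O(\mathbb D)^r$ close enough to $g$, there is a map $j:C\to Y$, as close to $\iota$ as we wish, such that $g'\circ j=0$ and the $dg'_i$ are independent along $j$. In the étale case $\delta_0\circ j=\delta_0\circ c$.

A small perturbation of a system of affinoid generators is again one. So $j$ is unramified, injective, and induces isomorphisms on residue fields. The zero locus of $g'$ in $Y$ is smooth of dimension one along $j(C)$. Therefore $j$ is an open immersion into this zero locus ([BGR, §7.3.3]).

*Step 3: making the equations global.* Approximate the $g_i$ by polynomials over $\mathbb Q_p$, and write these polynomials as $p^{-b}f_i$, where the $f_i$ have coefficients in $p\mathbb Z_p$. Apply Theorem 3.3 to the $f_i$.

The $D$-th power of the maximal ideal tends to zero uniformly on $\mathbb D$. So for large $D$, Step 2 applies to $g'=p^{-b}f'$. We obtain an open immersion of $C$ into
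$$\{f_1'=\dots=f'_r=0\}=(\mathrm{Spf}\,R_Q)^{\rm rig}\times_{\mathfrak X_p}\mathcal U .$$

Put $N=N_0\ell_0\prod_{q\in Q}q$. All our local conditions away from $p$ imply the unipotent condition. So the space above is a closed subspace of the curve $\mathcal Z(N)$. It is smooth of dimension one along the connected open set $j(C)$. There it coincides with a single irreducible component of $\mathcal Z(N)$. ∎

Together with Theorem 4.1, this proves Theorem 1.2.

### 4.3. Slopes and weight maps

**Lemma 4.3.** *There is a representation $\bar\rho$ satisfying (H) for which $v_p(\delta(p))$ takes every positive rational value on $\mathcal U$.*

*Proof.* Lift a supersingular curve over $\mathbb F_p$ to a curve $y^2+xy=x^3+a_4x+a_6$ over $\mathbb Z$. Its invariants are $c_4=1-48a_4$ and $c_6=-1+72a_4-864a_6$. By the Chinese remainder theorem we can choose $a_6$ so that they are coprime. The curve is then semistable.

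Its $p$-torsion $\bar\rho$ is irreducible, hence surjective by [Se, Proposition 21]. So (H) holds, with $\bar r=\mathrm{ind}(\omega_2)$. Here $\omega_2$ is a fundamental character of level two. We write $\omega=\omega_2^{p+1}$, and use the same letter for its Teichmüller lift.

Let $V_{k,a}$ be the usual irreducible crystalline representation of weight $k$, Frobenius trace $a$ and determinant $\varepsilon^{k-1}$. Its reduction is $\mathrm{ind}(\omega_2^{k-1})$ in each of the following cases ([BLZ]; see [Be, Théorème 5.2.1]):

- $2\le k\le p+1$ and $v_p(a)>0$;
- $v_p(a)>\lfloor (k-2)/(p-1)\rfloor$.

For $k=i(p+1)$, this reduction is $\bar r\otimes\omega^{i-1}$. Consider the interval $(0,p/2)$ for $i=1$, and the intervals
$$\bigl(\lfloor (k-2)/(p-1)\rfloor,\ (k-1)/2\bigr)\qquad\text{for } i\ge2 .$$
Since $p\ge5$, they cover $(0,\infty)$.

Given $h$, choose $i$ such that the $i$-th interval contains $h$. Choose $\alpha$ of valuation $h$ with $\alpha^2/p^{k-1}\notin\{1,p^{\pm1}\}$, and put $a=\alpha+p^{k-1}/\alpha$. Let $\delta_0$ be the square root of $z^{k-2}$ congruent to $\omega^{i-1}$, and put $\delta(p)=\alpha$. Then $V_{k,a}\otimes(\delta_0\circ\varepsilon)^{-1}$ is a lift of $\bar r$ with regular parameter $(\varepsilon\delta,\delta^{-1})$. ∎

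**Corollary 4.4.** *Theorem 1.1 holds.*

*Proof.* By [El, Théorème 7], the curve $C$ is an open subspace of a smooth projective curve. That curve has a theta characteristic over a finite extension $E'$, so $\Omega^1_{C_{E'}}$ is a square. Enlarge $E'$ so that $\mathcal U$ has an $E'$-point of slope $h$. Apply Theorem 1.2 to the constant map with that value. A sufficiently close map also has constant slope $h$. ∎

**Corollary 4.5.** *Let $h>0$ be rational, and let $C$ be a geometrically connected finite étale cover of the closed unit disc over a finite extension of $\mathbb Q_p$. After a finite extension of scalars, this cover is isomorphic to the weight map of an affinoid open subspace of slope $h$ in a component of some $\mathcal E(N)$, over a small disc in $\mathcal W$.*

*Proof.* The bundle $\Omega^1_C$ is trivial. Identify the unit disc with a small disc in $\mathcal U$ on which $\delta(p)$ is constant of valuation $h$. Then apply the last assertion of Theorem 1.2. The map $\delta_0\mapsto\delta_0^2$ is an isomorphism between components of $\mathcal W$, since $p$ is odd. ∎

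**Remark 4.6.** The obstruction in Theorem 1.3 does occur. Take a curve of genus two with good reduction, and let $C$ be the complement of the residue disc of a point $x$ that is not a Weierstrass point of the reduction. A nowhere vanishing differential on $C$ would reduce, after scaling, to a differential with divisor $2x$. No such differential exists. So, even after extending scalars, $C$ is not open in any $\mathcal Z(N)$. By Theorem 4.2, after such an extension it is open in a component of one.

## 5. Appendix

### 5.1. The image of a full lift

Part (i) of the following lemma is a form of a well-known result of Boston.

**Lemma 5.1.** *Let $\rho$ be a full lift to a finite ring $A$, with image $\Gamma$.*

1. *The group $\Gamma$ consists of all matrices whose determinant lies in the image of $\mathbb Z_p^\times$.*
2. *We have $H^1(\Gamma,M^*)=0$ and $H^1(\Gamma,M)=\mathfrak t_A$.*
3. *Classes $h_i,\varphi_j$ as in Lemma 3.1 define a surjection $\ker\rho\to M^b\oplus(M^*)^d$.*

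*Proof.* We use two standard facts, valid for $p\ge5$. First, the map $\mathrm{SL}_2(\mathbb Z/p^2)\to\mathrm{SL}_2(\mathbb F_p)$ has no section. Second, $H^1(\mathrm{GL}_2(\mathbb F_p),M)=0$.

Let $K_i$ be the kernel of $\mathrm{SL}_2(A)\to\mathrm{SL}_2(A/\mathfrak m_A^i)$. Then $K_i/K_{i+1}=M\otimes\mathfrak m_A^i/\mathfrak m_A^{i+1}$. Since $[M,M]=M$, we have $[K_1,K_1]=K_2$.

(i) It suffices to show that $H=[\Gamma,\Gamma]$ contains $K_1$. By the above, we may assume $\mathfrak m_A^2=0$. The group $H$ surjects onto $\mathrm{SL}_2(\mathbb F_p)$, and $H\cap K_1=M\otimes W$ for a subspace $W\subset\mathfrak m_A$.

Suppose $W\ne\mathfrak m_A$. Passing to a quotient, we may assume that $A$ has order $p^2$ and that $H\cap K_1=1$. The first fact excludes $A=\mathbb Z/p^2$. If $A$ is the ring of dual numbers, then $\rho$ factors through $\mathrm{GL}_2(\mathbb F_p)$. By the second fact, this contradicts fullness.

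(ii) By (i), the group $\Gamma$ contains the scalar $2$. This central element acts on $M^*$ by $4\ne1$, so $H^1(\Gamma,M^*)=0$.

The kernel of $\Gamma\to\mathrm{GL}_2(\mathbb F_p)$ is the product of $K_1$ and a group of scalars. Inflation-restriction therefore embeds $H^1(\Gamma,M)$ in
$$\mathrm{Hom}_\Gamma(K_1,M)=\mathrm{Hom}(\mathfrak m_A/\mathfrak m_A^2,\mathbb F_p).$$
A class whose linear form is non-zero on $p$ would give a section of $\mathrm{SL}_2(\mathbb Z/p^2)\to\mathrm{SL}_2(\mathbb F_p)$. So the image lies in $\mathfrak t_A$. All of $\mathfrak t_A$ occurs.

(iii) The image is a submodule of a semisimple module. If it were proper, a non-trivial linear combination of the $h_i$, or of the $\varphi_j$, would vanish on $\ker\rho$. This contradicts (ii). ∎

### 5.2. Perturbing equations

**Lemma 5.2.** *Let $A$ be an affinoid algebra, and let $F\in A\langle z_1,\dots,z_s\rangle^r$. Suppose that $F(0)=0$ and that the Jacobian $A^s\to A^r$ at $0$ is surjective. Then every $F'$ close enough to $F$ has a zero $z\in A^s$ at which its Jacobian is surjective, and $z$ can be taken to tend to $0$ as $F'\to F$.*

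*Proof.* Fix a submultiplicative Banach norm on $A$, and let $\sigma$ be a right inverse of the Jacobian. Replace $F(z)$ by $p^{-a}F(p^a\sigma z)$ with $a$ large, and do the same to $F'$. We may then assume that $s=r$ and that $F(z)-z$ has Gauss norm less than $1$.

The same holds for $F'$ when it is close to $F$. So $z\mapsto z-F'(z)$ is a contraction of the unit ball of $A^r$. Its fixed point is a zero of $F'$, of norm at most $\|F'(0)\|$. The Jacobian there differs from the identity by a matrix of norm less than $1$, so it is invertible. ∎
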